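\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true, citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\DeclareMathOperator{\rk}{rk}

\title[Lann\'er diagrams and flats]{Lann\'er diagrams and flats in reflection groups of high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20F55, 20F67, 51F15, 52B05}

\begin{document}

\begin{abstract}
We study Coxeter groups that act properly and cocompactly on contractible \(n\)-manifolds. By the work of Vinberg and Moussong, such a group contains \(\Z^2\) as soon as \(n \geqslant 30\). We prove that it always contains a free abelian group of rank greater than \(n/1440\), so the least possible rank grows linearly with \(n\). As a corollary, we obtain a version of Vinberg's dimension bound for nonpositively curved spaces of any rank.

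For groups with a flag nerve we improve the bound to \(n/14\). For right-angled groups we show that the least possible rank lies between \(n/6\) and \(\lceil n/4 \rceil\).
\end{abstract}

\maketitle

\section{Introduction}

A Coxeter group is of \emph{manifold type} and of \emph{dimension} \(n\) if it is a virtual Poincar\'e duality group of dimension \(n\). Every Coxeter group that acts properly and cocompactly on a contractible \(n\)-manifold is of this kind. The classical examples are the reflection groups of compact Coxeter polytopes in \(\Hy^n\). They are known for \(n \leqslant 8\) (\cite{Bug92}), and Vinberg (\cite{Vin84}) proved that there are none for \(n \geqslant 30\). Groups of manifold type, on the other hand, are abundant in every dimension, since each flag triangulation of a sphere defines one (\cite{Dav83}).

Moussong (\cite{Mou88}) observed that Vinberg's argument applies to all of them: a word hyperbolic Coxeter group of manifold type has dimension at most \(29\) (see \cite[Proposition~12.6.7]{Dav08}). By Moussong's criterion of hyperbolicity, every group of larger dimension contains \(\Z^2\). This leaves open the higher rank form of Vinberg's theorem. How large are the free abelian subgroups, and hence the flats, that a group of manifold type and of dimension \(n\) is forced to contain? We have not found this question in print, and we know of no earlier general answer beyond rank \(2\).

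Let us recall the neighbouring results. Most of them belong to rank one. For polytopes of finite volume in \(\Hy^n\), Prokhorov (\cite{Pro86}) proved that \(n \leqslant 995\), and Guo and Zheng (\cite{GZ26}) recently lowered this to \(81\); see also the work of Kolpakov (\cite{Kol26a, Kol26b}). For compact polytopes whose Lann\'er subdiagrams all have order \(2\), Burcroff (\cite{Bur22}) obtained \(n \leqslant 13\) and Alexandrov (\cite{Ale22}) obtained \(n \leqslant 12\). The results closest to higher rank are combinatorial. Kalai (\cite{Kal90}) showed that a simple polytope of dimension \(n \geqslant 2k^2\) without triangles has a face that is a \(k\)-cube. For right-angled groups with a polytopal nerve, this gives a free abelian subgroup of rank about \(\sqrt{n/2}\). De Loera, Fang, Guo, Lu and Zheng (\cite{DFGLZ26}) proved that every simple \(n\)-polytope has a simplex or a cube of dimension of order \(\log n\) among its faces.

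Our starting point is the proof of \cite[Theorem~C]{Ale22}, which goes back to \cite{Vin84} and \cite{Bur22}. There, Nikulin's inequality supplies many quadrilateral faces, and each of them carries two Lann\'er diagrams. In \(\Hy^n\) these diagrams must be joined, whereas elliptic diagrams have too few edges to join so many pairs. We use the same scarcity of edges to produce many diagrams that are \emph{not} joined to each other. The new difficulty comes from large parabolic subdiagrams, which can make triangles very frequent. To deal with them, we apply Nikulin's inequality to faces of dimension about \(n/80\). Averaging over faces of dimension greater than two is an idea of \cite{Kal90}.

\subsection{Free abelian subgroups of groups of manifold type}

Let \((W, S)\) be a Coxeter system with \(S\) finite. A subset of \(S\) is \emph{elliptic} if it generates a finite group. The elliptic subsets are the simplices of the \emph{nerve} of \(W\). A \emph{missing face} is a minimal non-elliptic subset; it is either a Lann\'er diagram or a connected parabolic diagram. For a missing face \(M\) we put
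\[
	\rho(M) = \begin{cases} |M| - 1, & \text{if \(M\) is parabolic}; \\ 1, & \text{if \(M\) is a Lann\'er diagram}. \end{cases}
\]
The group generated by \(M\) contains \(\Z^{\rho(M)}\). Two subsets of \(S\) are \emph{orthogonal} if they are disjoint and no edge of the Coxeter diagram joins them. Pairwise orthogonal subsets generate a direct product.

\begin{maintheorem} \label{theorem: main}
	Suppose that the nerve of \((W, S)\), or the link of one of its simplices, is a homology \((d - 1)\)-sphere with \(d \geqslant 1\). Then there are pairwise orthogonal missing faces \(M_1, \dots, M_k\) such that
	\[
		\rho(M_1) + \dots + \rho(M_k) > \frac{d}{1440}.
	\]
\end{maintheorem}

Denote by \(\rk W\) the largest rank of a free abelian subgroup of \(W\). Denote by \(\varphi(n)\) the minimum of \(\rk W\) over all Coxeter groups of manifold type and of dimension \(n\). Theorem~\ref{theorem: main} determines the order of growth of this function.

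\begin{maintheorem} \label{theorem: rank}
	For every \(n \geqslant 1\) we have \(n/1440 < \varphi(n) \leqslant \lceil n/8 \rceil\).
\end{maintheorem}

Some assumption on the nerve is necessary, because there are word hyperbolic Coxeter groups of arbitrarily large virtual cohomological dimension (\cite{JS03}). We have not optimized the constant, and in rank one Vinberg's bound is much better than ours. The following corollary gives two analogues of that bound in arbitrary rank.

\begin{corollary} \label{corollary: applications}
	Let the nerve of \((W, S)\) be a homology \((n - 1)\)-sphere, \(n \geqslant 1\).
	\begin{enumerate}
		\item Let \(X\) be a proper \(\mathrm{CAT}(0)\) space with a cocompact isometry group whose flats have dimension at most \(k\), for example a symmetric space of non-compact type and of rank \(k\). If \(W\) embeds quasi-isometrically in \(X\), then \(n < 1440k\).
		\item Suppose that \(S\) contains no connected parabolic subdiagram of order \(\geqslant 3\). Form the Gram matrix of \(S\) with arbitrary entries less than \(-1\) at the edges labelled \(\infty\). Then its negative inertia index is greater than \(n/1440\).
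	\end{enumerate}
\end{corollary}

\subsection{Groups with a flag nerve}

The nerve is \emph{flag} if every missing face has two elements. The reflection groups of the \(3\)-free polytopes studied in \cite{Bur22, Ale22} have this property, and so do all right-angled Coxeter groups. Here \(2\)-dimensional faces are enough, and the constants become small.

\begin{maintheorem} \label{theorem: flag}
	Let the nerve of \((W, S)\) be a flag homology \((n - 1)\)-sphere, \(n \geqslant 1\). Then some subset of \(S\) generates a direct product of more than \(n/14\) infinite dihedral groups. If \(W\) is right-angled, then \(n/14\) can be replaced by \(n/6\). For every \(n\) there is such a right-angled group with \(\rk W \leqslant \lceil n/4 \rceil\).
\end{maintheorem}

\section{Preliminaries}

\subsection{Coxeter diagrams}

The \emph{Coxeter diagram} of \((W, S)\) has vertex set \(S\). Two vertices \(s, t\) are \emph{joined} if the order \(m_{st}\) of \(st\) is at least \(3\), and the edge is labelled by \(m_{st}\). We identify a subset of \(S\) with the subdiagram that it spans. Paths, distances and components always refer to the diagram, not to the nerve. We write \(T + s\) for \(T \cup \{s\}\) and \(T - s\) for \(T \setminus \{s\}\). An edge labelled \(\infty\) is counted as a Lann\'er diagram of order \(2\).

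\begin{theorem}[\cite{Cox34, Lan50}] \label{theorem: missing faces}
	Every missing face is connected. It is either a parabolic diagram, which generates a cocompact Euclidean reflection group of dimension \(|M| - 1\), or a Lann\'er diagram, which has order at most \(5\) and generates a cocompact hyperbolic reflection group.
\end{theorem}

\subsection{Elliptic diagrams}

A \emph{tripod} of type \((a, b, c)\) is a tree formed by three paths of lengths \(a, b, c\) that issue from one vertex. A \emph{leaf} is a vertex of degree at most one.

\begin{theorem}[\cite{Cox34}]
	With the labels ignored, a connected elliptic diagram is a path or a tripod of type \((1, 1, c)\), \((1, 2, 2)\), \((1, 2, 3)\) or \((1, 2, 4)\).
\end{theorem}

In particular, every such tripod is a path with one extra leaf, which gives the following.

\begin{corollary} \label{corollary: elliptic}
	Let \(C\) be a connected elliptic diagram.
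	\begin{enumerate}
		\item \(C\) is a tree with at most three leaves.
		\item Every vertex of \(C\) has at most nine other vertices within distance \(4\).
		\item After one vertex is deleted from \(C\), at most two of the remaining components have more than one vertex.
	\end{enumerate}
\end{corollary}

Call a vertex \(x\) of a connected elliptic diagram \(C\) a \emph{port} if there is an elliptic diagram \(C + s\) in which the new vertex \(s\) is joined to \(x\).

\begin{lemma} \label{lemma: ports}
	Let \(C\) be a connected elliptic diagram.
	\begin{enumerate}
		\item To every port \(x\) one can assign a leaf \(z(x)\) of \(C\) within distance \(2\) of \(x\), so that any two ports with the same leaf are within distance \(2\) of each other.
		\item Among any three ports, two are within distance \(2\) of each other.
	\end{enumerate}
\end{lemma}

\begin{proof}
	Let \(C\) be a path. A port is within distance \(2\) of an end, since otherwise \(C + s\) would contain a tripod of type \((1, 3, 3)\). Take this end as \(z(x)\). Both claims follow.

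	Let \(C\) be a tripod. A port is a leaf, since \(C + s\) has only one vertex of degree greater than two and this degree is three. Put \(z(x) = x\). In type \((1, 1, c)\), two of the three leaves are at distance \(2\). In the other types the leaf of the shortest arm is not a port, because \(C + s\) cannot contain a tripod of type \((2, 2, 2)\).
\end{proof}

\subsection{Homology spheres}

A finite simplicial complex \(L\) is a \emph{homology \((d - 1)\)-sphere} if the link of every simplex with \(j \geqslant 0\) vertices has the integral homology of a sphere of dimension \(d - j - 1\). In such a complex every maximal simplex has \(d\) vertices, every simplex with \(d - 1\) vertices lies in exactly two maximal ones, and the link of every simplex with \(d - 2\) vertices is a cycle.

\begin{theorem}[\cite{Dav98}; see {\cite[Theorem~10.9.2]{Dav08}}] \label{theorem: davis}
	A Coxeter group is of manifold type and of dimension \(n\) if and only if it is the product of a finite Coxeter group and a Coxeter group whose nerve is a homology \((n - 1)\)-sphere.
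\end{theorem}

Denote by \(a_j\) the number of simplices of \(L\) with \(d - j\) vertices, and put \(a_{-1} = 0\). If \(L\) is dual to a simple polytope, then \(a_j\) counts its \(j\)-dimensional faces. A homology sphere is Cohen--Macaulay and satisfies the Dehn--Sommerville relations (see \cite[Chapter~II]{Sta96}). Hence
\[
	a_j = \sum_{i = 0}^d h_i \binom{i}{j}, \qquad \text{where } h_i = h_{d - i} \geqslant 0 \text{ and } h_0 = 1.
\]
This is all that Nikulin's inequality (\cite{Nik81}) requires. We include a proof of the form that we use.

\begin{proposition} \label{proposition: nikulin}
	For \(1 \leqslant j \leqslant d\) we have \((d - 2j + 2)\, a_{j - 1} \leqslant 2j\, a_j\). For \(j = 2\) the inequality is strict.
\end{proposition}

\begin{proof}
	Since \(j \binom{i}{j} = (i - j + 1) \binom{i}{j - 1}\), the difference of the two sides equals
	\[
		\sum_i h_i (2i - d) \binom{i}{j - 1} = \frac{1}{2} \sum_i h_i (2i - d) \left( \binom{i}{j - 1} - \binom{d - i}{j - 1} \right).
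	\]
	Every term on the right is non-negative. For \(j = 2\) the term with \(i = 0\) is positive.
\end{proof}

\section{Proof of Theorems~A and B}

Fix an elliptic set \(T_0\), possibly empty, whose link in the nerve is a homology \((d - 1)\)-sphere. The numbers \(a_j\) refer to this link. Denote by \(r\) the maximum of \(\sum \rho(M_i)\) over all families of pairwise orthogonal missing faces. We have to show that \(r > d/1440\).

In this section \(T\) always denotes an elliptic set containing \(T_0\). Put
\[
	m(T) = d - |T \setminus T_0|, \qquad \Lambda(T) = \{s \in S \setminus T : T + s \text{ is elliptic}\}, \qquad N(T) = |\Lambda(T)|.
\]
One may think of \(T\) as a face of dimension \(m(T)\) with the set of facets \(\Lambda(T)\). Two distinct vertices \(s, t \in \Lambda(T)\) are \emph{compatible} if \(T + s + t\) is elliptic. They are \emph{close} if they are compatible and the diagram \(T + s + t\) contains a path of length at most \(4\) between them. Denote by \(e(T)\) the number of unordered close pairs.

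We first find a face with few facets and few close pairs. Then we pass to a smaller face with no close pairs at all, and read off the orthogonal missing faces from its diagram.

\subsection{A face with few facets}

\begin{lemma} \label{lemma: averaging}
	There is a set \(T\) with \(3m(T) - N(T) - 2e(T) > d/160\).
\end{lemma}

\begin{proof}
	Let \(m = \lceil d/80 \rceil\) and \(y = (m - 1)/d < 1/80\). We average over the \(a_m\) sets \(T\) with \(m(T) = m\).

	Counting pairs \((T, s)\) by the set \(T + s\), we get \(\sum N(T) = (d - m + 1)\, a_{m - 1}\). By Proposition~\ref{proposition: nikulin}, the mean of \(N(T)\) is at most
	\[
		\frac{2m(d - m + 1)}{d - 2m + 2} = 2m \cdot \frac{1 - y}{1 - 2y} \leqslant \frac{79}{39}\, m.
	\]

	An ordered close pair \((s, t)\) for \(T\) is determined, together with \(T\), by the elliptic set \(U = T + s + t\), a vertex \(s \in U \setminus T_0\), and a vertex \(t\) within distance \(4\) of \(s\) in \(U\). Corollary~\ref{corollary: elliptic}(2) gives \(\sum 2e(T) \leqslant 9(d - m + 2)\, a_{m - 2}\). Applying Proposition~\ref{proposition: nikulin} twice, we see that the mean of \(2e(T)\) is at most
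	\[
		9(d - m + 2) \cdot \frac{2(m - 1)}{d - 2m + 4} \cdot \frac{2m}{d - 2m + 2}
		\leqslant 36m \cdot \frac{y}{1 - 2y} \cdot \frac{1 - y}{1 - 2y}
		\leqslant \frac{36 \cdot 79}{78^2}\, m.
	\]
	Since \(\frac{79}{39} + \frac{36 \cdot 79}{78^2} < \frac{5}{2}\), the mean of \(3m - N(T) - 2e(T)\) exceeds \(m/2 \geqslant d/160\).
\end{proof}

\subsection{Reduction}

Call \(T\) \emph{reduced} if it has no close pairs and every vertex of \(\Lambda(T)\) is incompatible with at most one other vertex of \(\Lambda(T)\). The first move in the proof below is familiar from the study of flag spheres with few vertices (see, e.g., \cite{LN17}).

\begin{lemma} \label{lemma: reduction}
	Every \(T\) is contained in a reduced set \(T'\) such that
	\[
		3m(T') - N(T') \geqslant 3m(T) - N(T) - 2e(T).
	\]
\end{lemma}

\begin{proof}
	Start with \(U = T\). While \(U\) is not reduced, add to it a vertex \(s \in \Lambda(U)\) that either
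	\begin{enumerate}
		\item[(a)] is incompatible with at least two vertices of \(\Lambda(U)\), or
		\item[(b)] belongs to a close pair for \(U\).
	\end{enumerate}
	The set \(\Lambda(U + s)\) consists of the vertices of \(\Lambda(U)\) compatible with \(s\), and \(m(U + s) = m(U) - 1\). So a move of type (a) does not decrease \(3m - N\), and a move of type (b) decreases it by at most \(2\). It remains to show that there are at most \(e(T)\) moves of type (b).

	Let \(\mathcal{G}\) be the graph on \(\Lambda(T)\) whose edges are the close pairs for \(T\). Suppose that \(s\) and \(t\) are close for some \(U \supseteq T\), and take a path of length at most \(4\) between them in the elliptic diagram \(U + s + t\). The vertices of this path outside \(T\) belong to \(\Lambda(T)\), and any two consecutive ones among them are close for \(T\). Hence \(s\) and \(t\) lie in the same component of \(\mathcal{G}\).

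	Thus a move of type (b) uses a vertex from a component of \(\mathcal{G}\) in which some other vertex is still unused. A component with \(v\) vertices admits at most \(v - 1\) such moves, and it has at least \(v - 1\) edges.
\end{proof}

From now on \(T\) is a fixed reduced set. The set \(\Lambda(T)\) splits into \(p\) incompatible \emph{pairs} and \(q\) \emph{free} vertices, the latter being compatible with all other vertices of \(\Lambda(T)\). We have \(N(T) = 2p + q\). A maximal elliptic set containing \(T\) has \(m(T)\) vertices in \(\Lambda(T)\), at most one from each pair. Therefore \(m(T) \leqslant p + q\) and
\begin{equation} \label{equation: pairs and free vertices}
	3m(T) - N(T) \leqslant p + 2q.
\end{equation}
We bound \(p\) and \(q\) separately. Corollary~\ref{corollary: elliptic}(3), applied to the component of \(s\) in \(T + s\), gives the following fact, which is used in both cases.
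\begin{equation} \label{equation: two components}
	\parbox{0.8\textwidth}{A vertex \(s \in \Lambda(T)\) is joined to at most two components of \(T\) that have more than one vertex.}
\end{equation}

\subsection{Incompatible pairs}

\begin{lemma} \label{lemma: pairs}
	\(p \leqslant 5r\).
\end{lemma}

\begin{proof}
	For each pair \(\{s, t\}\) choose a missing face contained in \(T + s + t\). It contains both \(s\) and \(t\), since \(T + s\) and \(T + t\) are elliptic. Define the \emph{territory} of the pair as the union of \(\{s, t\}\) and all components of \(T\) joined to \(s\) or \(t\). The chosen missing face is connected, so it lies in the territory.

	Vertices from different pairs are compatible and not close. In particular they are not joined, so two territories are orthogonal unless they share a component of \(T\). If vertices from two different pairs are joined to a component \(C\), then they are joined to ports of \(C\) at distance at least \(3\) from each other. Hence a shared component has more than one vertex, and by Lemma~\ref{lemma: ports}(2) it belongs to only two territories. By \eqref{equation: two components}, every territory is therefore orthogonal to all but at most four of the others.

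	A graph of maximal degree at most \(4\) is \(5\)-colourable. So at least \(p/5\) of the chosen missing faces are pairwise orthogonal, and each has \(\rho \geqslant 1\).
\end{proof}

\subsection{Free vertices}

A free vertex is close to no vertex of \(\Lambda(T)\), although it is compatible with all of them. Cutting a path at its first return to \(\Lambda(T)\), we obtain the following.
\begin{equation} \label{equation: distance}
	\parbox{0.8\textwidth}{Every path in the diagram \(T \cup \Lambda(T)\) from a free vertex to another vertex of \(\Lambda(T)\) has length at least \(5\).}
\end{equation}

Among the maximal elliptic sets containing \(T\), choose a set \(\sigma\) with the fewest free vertices. Let \(G\) be the set of free vertices outside \(\sigma\). For every \(g \in G\) the set \(\sigma + g\) is not elliptic. Fix a missing face \(M_g \subseteq \sigma + g\). It contains \(g\) and lies in \(T \cup \Lambda(T)\).

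\begin{lemma} \label{lemma: covering}
	\(\sum_{g \in G} \rho(M_g) \geqslant 5q/2\).
\end{lemma}

\begin{proof}
	First we show that the sets \(M_g\) cover all free vertices. Let \(s \in \sigma\) be free. The set \(\sigma - s\) contains \(T_0\), so it lies in exactly one maximal elliptic set \(\sigma - s + g\) other than \(\sigma\). This set contains \(T\), and hence \(g \in \Lambda(T)\). By the choice of \(\sigma\), the vertex \(g\) is free. The non-elliptic set \(M_g\) is not contained in \(\sigma - s + g\). Thus \(s \in M_g\).

	Now let \(M_g\) contain \(t \geqslant 1\) free vertices. It suffices to show that \(\rho(M_g) \geqslant 5t/2\). Since \(T + g\) is elliptic, \(M_g\) contains a vertex of \(\Lambda(T)\) other than \(g\). By \eqref{equation: distance} we get \(|M_g| \geqslant 6\). So \(M_g\) is parabolic by Theorem~\ref{theorem: missing faces}, and \(\rho(M_g) = |M_g| - 1 \geqslant 5\). This settles the case \(t = 1\). If \(t \geqslant 2\), consider a closed walk that traverses every edge of a spanning tree of \(M_g\) twice. It has length \(2\rho(M_g)\) and visits all \(t\) free vertices. By \eqref{equation: distance}, its length is at least \(5t\).
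\end{proof}

\begin{lemma} \label{lemma: free}
	\(q \leqslant 2r\).
\end{lemma}

\begin{proof}
	Define the \emph{territory} of \(g \in G\) as the union of \(\{g\}\) and all components of \(\sigma\) joined to \(g\). It contains \(M_g\). No two vertices of \(G\) are joined, so two territories are orthogonal unless they share a component of \(\sigma\).

	\emph{Each territory contains at most two shared components.} By \eqref{equation: distance}, all neighbours of \(g\) in \(\sigma\) lie in \(T\). Suppose that \(g\) is joined to a one-vertex component \(\{x\}\) of \(T\). Again by \eqref{equation: distance}, no other vertex of \(\Lambda(T)\) is joined to \(x\). So \(\{x\}\) is a component of \(\sigma\), and it is not shared. The claim now follows from \eqref{equation: two components}.

	\emph{Each component \(D\) of \(\sigma\) lies in at most three territories.} Let \(g \in G\) be joined to \(x \in D\). Then \(x\) is a port of a component \(C \subseteq D\) of \(T\). The leaf \(z(x)\) of \(C\) given by Lemma~\ref{lemma: ports}(1) is within distance \(3\) of \(g\). By \eqref{equation: distance}, no vertex of \(\Lambda(T)\) other than \(g\) is joined to \(z(x)\). Hence \(z(x)\) is also a leaf of \(D\). If two vertices of \(G\) gave the same leaf, their ports would be within distance \(2\) of each other, contrary to \eqref{equation: distance}. The claim follows because \(D\) has at most three leaves.

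	Thus every territory is orthogonal to all but at most four of the others, and the missing faces \(M_g\) split into five families of pairwise orthogonal ones. Lemma~\ref{lemma: covering} gives \(5r \geqslant \sum_g \rho(M_g) \geqslant 5q/2\).
\end{proof}

\subsection{End of the proofs}

\begin{proof}[Proof of Theorem~\ref{theorem: main}]
	By Lemmas~\ref{lemma: averaging} and~\ref{lemma: reduction}, there is a reduced set \(T\) with \(3m(T) - N(T) > d/160\). Inequality \eqref{equation: pairs and free vertices} and Lemmas~\ref{lemma: pairs} and~\ref{lemma: free} yield
	\[
		\frac{d}{160} < p + 2q \leqslant 9r. \qedhere
	\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem: rank}]
	The lower bound follows from Theorems~\ref{theorem: davis} and~\ref{theorem: main}, since \(\rk W \geqslant r\). For the upper bound, write \(n\) as a sum of \(k = \lceil n/8 \rceil\) integers \(n_i\) between \(1\) and \(8\). Each \(\Hy^{n_i}\) admits a cocompact reflection group (see \cite{Bug92} for the largest dimensions). The product of these groups is of manifold type and of dimension \(n\). An abelian subgroup of the product projects to a virtually cyclic subgroup of each factor, so its rank is at most \(k\).
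\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary: applications}]
	(1) The group \(W\) acts properly and cocompactly on a \(\mathrm{CAT}(0)\) space (\cite{Mou88}) and contains \(\Z^r\) with \(r > n/1440\). By the Flat Torus Theorem (\cite[Theorem~II.7.1]{BH99}), this subgroup is quasi-isometrically embedded. So \(\mathbb{R}^r\) embeds quasi-isometrically in \(X\). By \cite[Theorem~C]{Kle99}, a proper cocompact \(\mathrm{CAT}(0)\) space with this property contains an \(r\)-dimensional flat. Hence \(r \leqslant k\).

	(2) Theorem~\ref{theorem: main} provides more than \(n/1440\) pairwise orthogonal Lann\'er diagrams. They span a block diagonal principal submatrix of the Gram matrix, and every block has a negative eigenvalue.
\end{proof}

\section{Proof of Theorem~C}

Let the nerve of \((W, S)\) be a flag homology \((n - 1)\)-sphere. For \(n = 1\) the group is infinite dihedral, so we assume that \(n \geqslant 2\). The numbers \(a_j\) now refer to the nerve itself.

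Let \(\sigma\) be a maximal elliptic set. For \(s \in \sigma\), denote by \(s^*\) the unique vertex outside \(\sigma\) such that \(\sigma - s + s^*\) is elliptic. The set \(\sigma + s^*\) contains a missing face. This missing face has two elements and must contain both \(s\) and \(s^*\). So \(s\) and \(s^*\) generate an infinite dihedral group.

An \emph{angle} at \(\sigma\) is a pair \(\{s, t\} \subseteq \sigma\). The link of \(\sigma - s - t\) is a cycle in which \(t^*, s, t, s^*\) follow one another. Since \(s\) and \(s^*\) are not adjacent in it, the cycle has length at least \(4\). Call the angle \emph{good} if this cycle has length \(4\) and no two consecutive vertices of the cycle are joined in the diagram. In that case \(\{s, s^*\}\) and \(\{t, t^*\}\) are orthogonal. All other angles are \emph{bad}.

\begin{lemma} \label{lemma: bad angles}
	The total number of bad angles is less than \(\frac{13}{2} n a_0\). If \(W\) is right-angled, it is less than \(\frac{5}{2} n a_0\).
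\end{lemma}

\begin{proof}
	Let \(c_k\) be the number of elliptic sets with \(n - 2\) vertices whose link is a \(k\)-cycle. Each of them gives \(k\) angles, so \(\sum k c_k = \binom{n}{2} a_0\). We also have \(\sum c_k = a_2\) and \(2a_1 = n a_0\). Proposition~\ref{proposition: nikulin} gives \(4a_2 > \frac{1}{2} n(n - 2) a_0\), and therefore
	\[
		\sum_{k \geqslant 5} k c_k \leqslant 5 \sum_{k \geqslant 4} (k - 4) c_k = 5 \left( \binom{n}{2} a_0 - 4a_2 \right) < \frac{5}{2} n a_0.
	\]

	The remaining bad angles come from \(4\)-cycles with two consecutive vertices joined in the diagram. We count these cycles as in \cite[Lemma~4.3]{Ale22}. Each of them is determined by a maximal elliptic set together with an edge of its diagram, and such a diagram has at most \(n - 1\) edges. So they give at most \(4(n - 1) a_0\) angles. In a right-angled group elliptic diagrams have no edges, and there are no such cycles.
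\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem: flag}]
	By Lemma~\ref{lemma: bad angles}, there is a maximal elliptic set \(\sigma\) whose bad angles form a graph on \(n\) vertices of mean degree less than \(13\), or less than \(5\) in the right-angled case. By Tur\'an's theorem, a graph on \(n\) vertices of mean degree \(\delta\) has an independent set of size at least \(n/(\delta + 1)\). We obtain an independent set \(I \subseteq \sigma\) with \(|I| > n/14\), or \(|I| > n/6\) respectively. The missing faces \(\{s, s^*\}\) with \(s \in I\) are pairwise orthogonal, and they generate the required product.

	For the last statement, write \(n\) as a sum of \(\lceil n/4 \rceil\) integers between \(1\) and \(4\). Take the corresponding product of the reflection groups of a segment and of the compact right-angled hyperbolic pentagon, dodecahedron and \(120\)-cell. Its nerve is a join of flag spheres, and its rank is estimated as in the proof of Theorem~\ref{theorem: rank}.
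\end{proof}

\begin{remark}
	The diagram of a compact Coxeter polytope in \(\Hy^n\) contains no two orthogonal Lann\'er diagrams. So for \(3\)-free polytopes Theorem~\ref{theorem: flag} returns the bound \(n \leqslant 13\) of \cite{Bur22}. The bound \(n \leqslant 12\) of \cite{Ale22} uses the sharper form of Nikulin's inequality in odd dimensions. We do not know whether the least rank of a right-angled group of manifold type and of dimension \(n\) is exactly \(\lceil n/4 \rceil\).
\end{remark}

\end{document}
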